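\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{lem}{Lemma}[section]
\newtheorem{theorem}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title{The smallest rank of an elementary abelian non-CI-group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A finite group is called a CI-group if any two isomorphic Cayley graphs of it are isomorphic by a group automorphism. This paper studies the smallest rank $r(p)$ of an elementary abelian $p$-group which is not a CI-group. The bounds in the literature are $6\le r(p)\le 2p+2$. We prove that $r(p)$ has order of magnitude exactly $(\log p)^{1/3}$ for almost all primes $p$. We first construct, for every prime $p\ge 59$, non-CI Cayley graphs in rank at most $6(\log_2p)^{1/3}+22$, by hiding the carries of base $p$ arithmetic in complete bipartite subgraphs. We then show that, for $p$ large compared with the rank, every failure of the CI-property forces an obstruction of this kind, and we count the primes at which such obstructions exist. It follows that the number of primes $p$ for which $C_p^n$ is not a CI-group is $2^{\Theta(n^3)}$. The same results hold for digraphs.
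\end{abstract}

\section{Introduction}

Let $G$ be a finite group and $S\subseteq G\setminus\{1\}$. The \emph{Cayley digraph} $\Cay(G,S)$ has vertex set $G$ and arcs $(g,sg)$ with $g\in G$, $s\in S$. It is a graph when $S=S^{-1}$. The group $G$ is called a \emph{DCI-group} if $\Cay(G,S)\cong\Cay(G,S')$ always implies that some automorphism of $G$ maps $S$ to $S'$, and a \emph{CI-group} if this holds for Cayley graphs. Elementary abelian groups are the central case in the classification of these groups (see \cite{Li,Palfy}), and in 1978 Babai and Frankl \cite{BF} asked whether all of them are CI-groups.

Let $r(p)$ be the smallest $n$ such that $C_p^n$ is not a CI-group. Hirasaka and Muzychuk \cite{HM} proved that $r(p)\ge5$, and Feng and Kov\'acs \cite{FK} that $r(p)\ge6$. In the other direction, $r(2)=6$ by Nowitz \cite{Nowitz} and $r(3)\le8$ by Morris \cite{Morris}. For general $p$, Muzychuk \cite{Muz} found directed counterexamples in rank $2p-1+\binom{2p-1}{p}$, and Spiga \cite{Spiga} in rank $4p-2$. Somlai \cite{Somlai} lowered the rank to $2p+3$, with undirected examples for $p\ge5$. An improvement to $2p+2$ is reported by P\'alfy \cite{Palfy}, who also poses the first half of the following question.

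\medskip
\noindent{\bf Question A}\, Is $r(p)$ bounded, or does it grow with $p$? If it grows, at what rate?
\medskip

Our first result replaces the linear upper bound by the cube root of a logarithm. Throughout, $\log$ is to base $2$.

\begin{theorem}\label{upper}
Let $p\ge59$ be a prime. If $n\ge6\lceil(\log p)^{1/3}\rceil+16$, then $C_p^n$ is not a CI-group.
\end{theorem}

Our second result goes in the opposite direction.

\begin{theorem}\label{lower}
There is an absolute constant $C$ with the following property. For every $n\ge1$ there is a positive integer $N_n$ with $\log N_n\le2^{Cn^3}$ such that $C_p^n$ is a DCI-group for every prime $p$ not dividing $N_n$.
\end{theorem}

The two exponents match, and we obtain the following answer to Question A.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ such that the following hold:
\begin{enumerate}[\rm(a)]
\item for all but $O(\sqrt x)$ of the primes $p\le x$,
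$$c(\log p)^{1/3}\le r(p)\le6(\log p)^{1/3}+22;$$
\item the number of primes $p$ for which $C_p^n$ is not a CI-group is $2^{\Theta(n^3)}$ as $n\to\infty$;
\item $r(p)\ge c(\log\log p)^{1/3}$ for every prime $p$.
\end{enumerate}
The same statements hold with DCI-groups in place of CI-groups.
\end{theorem}

We do not determine the order of $r(p)$ on the sparse set of primes excluded in (a).

Our use of carries echoes an idea of Zhou and Zhou \cite[Section~6]{ZZ}. They showed that certain metacirculants are Cayley graphs of non-metacyclic groups by splitting off a base $p$ digit. The resulting map is not a homomorphism, but the carries it creates move vertices only within the parts of complete bipartite subgraphs, so it is still a graph isomorphism. We hide carries similarly, in many directions at once. The carries come from a family of vectors over $\F_p$ whose linear relations cannot be lifted modulo $p^2$, and both bounds for $r(p)$ are obtained by studying such families. The outer shape of our examples, a shear between two unions of affine subspaces, is that of \cite{Muz,Spiga,Somlai}.

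Several other ideas are borrowed. The family in Section~\ref{sec:upper} encodes arithmetic by incidences in the manner of von Staudt, and the exponent $3$ parallels Nelson's count of representable matroids \cite{Nelson}. The patching in Section~\ref{sec:div} is modelled on the gluing of Whitney jets over regularly situated sets \cite{Mal}, and the use of a lift modulo $p^2$ recalls \cite{DI}. Lemma~\ref{gradient} is an arithmetic form of the \L ojasiewicz gradient inequality, proved with the perturbation method of Canny \cite{Canny}.

The paper is arranged as follows. Section~\ref{sec:pre} contains notation and basic facts, and Theorem~\ref{upper} is proved in Section~\ref{sec:upper}. In Section~\ref{sec:pgroups} we prove some results on $p$-groups, which allow us to differentiate an isomorphism of Cayley digraphs in each direction, modulo a subspace. In Section~\ref{sec:div} we show that such derivatives are consistent with a linear map whenever certain relations lift modulo $p^2$. Section~\ref{sec:primes} bounds the primes at which they may fail to lift. Theorems~\ref{lower} and~\ref{main} are proved in Section~\ref{sec:final}.

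\section{Preliminaries}\label{sec:pre}

\subsection{Definitions and notation}

Let $V=\F_p^d$, with standard basis $e_1,\dots,e_d$ and dual space $V^*$. We write $\Z_p$ for the ring of $p$-adic integers. For a scalar, vector or linear form $a$ over $\F_p$, denote by $\hat a$ its integer lift with entries in $\{0,\dots,p-1\}$.

A function on $V$ with values in an $\F_p$-space is given by a unique polynomial with all exponents less than $p$. Its \emph{degree} is the degree of this polynomial, with $\deg0=-\infty$. The group algebra $\F_p[V]$ acts on functions by $([s]f)(x)=f(x+s)$, and we put $\Delta_s=[s]-1$. If $f$ has degree $e\ge1$, then every spanning set of $V$ contains some $s$ such that $\Delta_sf$ has degree exactly $e-1$. Given an integer $D<p$, put
$$\partial_s=\sum_{i=1}^D\frac{(-1)^{i-1}}{i}\Delta_s^i.$$
By Newton's interpolation formula, if $m\mapsto f(x+ms)$ is a polynomial of degree at most $D$, then $\partial_sf(x)$ is its derivative at $m=0$.

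We will use the fact that an inconsistent linear system in $N$ unknowns has at most $N+1$ equations of which some linear combination reads $0=1$.

\subsection{Cayley digraphs}

If $V\le V'$ and $S\subseteq V$, then $\Cay(V',S)$ is a disjoint union of copies of $\Cay(V,S)$. Moreover, any isomorphism between subspaces of $V$ extends to $V$. Hence the CI- and DCI-properties pass from $V'$ to $V$.

Permutations act on the left. Let $T$ be the group of translations $\tau_v:x\mapsto x+v$ of $V$, let $G$ be a permutation group on $V$ containing $T$, and let $S$ be an orbit of the stabilizer $G_0$. Then $G$ preserves $\Cay(V,S)$. Put $\rad(S)=\{w\in V\mid S+w=S\}$. The cosets of $\langle S\rangle$ are the components of $\Cay(V,S)$, and the cosets of $\rad(S)$ are the classes of vertices with equal out-neighbourhoods. So both form $G$-invariant partitions of $V$.

The next lemma is standard. Part (a) is Schur's theorem on multipliers (see \cite[Theorem~23.9]{WI}).

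\begin{lem}\label{basic}
With the notation above, the following hold.
\begin{enumerate}[\rm(a)]
\item For $m\in\F_p^*$, the set $mS$ is an orbit of $G_0$. If $\varphi$ is a permutation of $V$ with $\varphi(0)=0$ and $\varphi T\varphi^{-1}\le G$, then $\varphi(m\varphi^{-1}(S))=mS$.
\item If $G$ is a $p$-group, then in suitable linear coordinates every $g\in G$ has the form
$$g(x)_j=x_j+f_{g,j}(x_1,\dots,x_{j-1}),\qquad 1\le j\le d.$$
\end{enumerate}
\end{lem}

\begin{proof}
(a) The adjacency matrix $A$ of $\Cay(V,S)$ is the sum of the permutation matrices of the $\tau_s$, $s\in S$, and also the sum of those of the $\varphi\tau_v\varphi^{-1}$, $v\in\varphi^{-1}(S)$. Take a prime $q\equiv m\pmod p$. In each sum the terms commute, so $A^q$ is congruent modulo $q$ to the sum of their $q$th powers. These two new sums are $0$--$1$ matrices. Hence they are equal and $G$-invariant. This gives the stated equality, and shows that multiplication by $m$ permutes the $G_0$-invariant sets, and so the orbits.

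(b) There is a chain of $G$-invariant partitions in which each block splits into $p$ blocks of the next partition. As $T\le G$, the blocks containing $0$ are subspaces $V=V_1>\dots>V_{d+1}=0$. The $p$-group $G_0$ fixes one of the $p$ points of $V_j/V_{j+1}$, and so fixes all of them. Applying this to $\tau_{-g(x)}g\tau_x$ gives $g(x+v)-g(x)-v\in V_{j+1}$ for $v\in V_j$. Now choose coordinates with $V_j=\langle e_j,\dots,e_d\rangle$.
\end{proof}

\subsection{Relations and their lifts}

Let $s_1,\dots,s_k\in V$. A \emph{relation} is a vector $w\in\F_p^k$ with $\sum_jw_js_j=0$. Its \emph{carry} is
$$b(w)=\frac1p\sum_j\hat w_j\hat s_j\bmod p\ \in V.$$

\begin{defi}
A linear space $\Lambda$ of relations is \emph{liftable} if the $s_j$ have lifts $\tilde s_j\in(\Z/p^2\Z)^d$ such that every $w\in\Lambda$ has a lift $\tilde w\in(\Z/p^2\Z)^k$, with the same support as $w$, satisfying $\sum_j\tilde w_j\tilde s_j=0$.
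\end{defi}

\begin{lem}\label{cert}
If $\Lambda$ is not liftable, then there is a family of at most $d\dim\Lambda+1$ pairs $(w^a,\ell_a)\in\Lambda\times V^*$ such that
\begin{enumerate}[\rm(a)]
\item $w^a_j\,\ell_a(s_j)=0$ for all $j$ and $a$;
\item $\sum_aw^a_j\ell_a=0$ for all $j$;
\item $\sum_a\ell_a(b(w^a))\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\tilde s_j=\hat s_j-pt_j$ with $t_j\in V$. A relation $w$ has a lift as required if and only if $b(w)-\sum_jw_jt_j$ lies in $V_w=\langle s_j\mid w_j\ne0\rangle$. Every linear map $\psi:\Lambda\to V$ has the form $w\mapsto\sum_jw_jt_j$. So the equations $\ell(\psi(w))=\ell(b(w))$, where $w\in\Lambda$ and $\ell\in V^*$ vanishes on $V_w$, form an inconsistent linear system in the entries of $\psi$. Take a combination of at most $d\dim\Lambda+1$ of them which reads $0=1$, and absorb its coefficients into the forms $\ell$.
\end{proof}

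\section{Proof of Theorem~\ref{upper}}\label{sec:upper}

\subsection{Isomorphisms from carries}

\begin{lem}\label{graphs}
Suppose that $s_1,\dots,s_k$ span an $\F_p$-space $U$ and that the space of all their relations is not liftable. If $p>2k+1$ and $n\ge k$, then $C_p^n$ is not a CI-group.
\end{lem}

\begin{proof}
Take pairs $(w^a,\ell_a)$ as in Lemma~\ref{cert}. By (b) we may define functions $h_j:U\to\F_p$ by
$$h_j(x)=\frac1p\sum_a\hat w^a_j\,\widehat{\ell_a(x)}\bmod p.$$
By (a), $\Delta_{s_j}h_j=0$. Moreover, $\sum_jh_j(x)s_j=\sum_a\ell_a(x)b(w^a)$. This is a linear function of $x$, with nonzero trace by (c). Write it as $\sum_j\beta_j(x)s_j$ with $\beta_j\in U^*$, and put $g_j=\beta_j-h_j$ and $c_j=\beta_j(s_j)$. Then
\begin{equation}\label{system}
\sum_jg_j(x)s_j=0,\qquad \Delta_{s_j}g_j=c_j\in\F_p,\qquad \sum_jc_j\ne0.
\end{equation}

Among all spaces $U$ with a spanning family and functions satisfying \eqref{system}, choose one with $k$ smallest. A zero vector could be deleted. If $s_i=\mu s_j$ with $i\ne j$, then $s_i$ could be deleted after replacing $g_j$ by $g_j+\mu g_i$. So the $s_j$ span distinct lines. Further, $U$ is not a nontrivial direct sum with each $s_j$ in one of the summands, since we could restrict to a summand on which the $c_j$ have nonzero sum. Therefore a linear map having every $s_j$ as an eigenvector is scalar.

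Let $\Lambda$ be the space of all relations of this family, so that $g=(g_1,\dots,g_k)$ maps $U$ to $\Lambda$. The space $V=U\oplus\Lambda$ has dimension $k$. With $j$ running over $\{1,\dots,k\}$, $a$ over $\{\pm1,\dots,\pm j\}$ and $w$ over $\Lambda$, define the inverse-closed sets
$$S=(\Lambda\setminus\{0\})\cup\{(as_j,w)\mid w_j=0\},\qquad
S'=(\Lambda\setminus\{0\})\cup\{(as_j,w)\mid w_j=ac_j\}.$$
The edges between two adjacent cosets of $\Lambda$ form disjoint complete bipartite graphs, which see only one coordinate $w_j$. Since $g_j(x+as_j)-g_j(x)=ac_j$, the map $(x,w)\mapsto(x,w+g(x))$ is an isomorphism from $\Cay(V,S)$ to $\Cay(V,S')$.

Suppose that $L\in{\rm GL}(V)$ maps $S$ to $S'$. Both sets project onto the same subset of $U$, consisting of $0$ and exactly $2j$ nonzero points of $\langle s_j\rangle$ for each $j$. As $p>2k+1$, this subset contains no nonzero subspace, and so $L(\Lambda)=\Lambda$. The map induced by $L$ on $U$ then fixes each line $\langle s_j\rangle$, and hence is a scalar $\mu\ne0$. Thus $L(x,0)=(\mu x,Mx)$ with $M:U\to\Lambda$ linear. From $(s_j,0)\in S$ we get $(Ms_j)_j=\mu c_j$. So the zero map $x\mapsto\sum_j(Mx)_js_j$ has trace $\mu\sum_jc_j\ne0$, a contradiction.
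\end{proof}

\subsection{A small family which does not lift}

\begin{proof}[Proof of Theorem~\ref{upper}]
Let $r=\lceil(\log p)^{1/3}\rceil\ge2$. Since $p\ge59$ and $p>2^{(r-1)^3}$, we have $p>2(6r+16)+1$. By Lemma~\ref{graphs} it suffices to give $6r+16$ integer vectors whose reductions modulo $p$ span $\F_p^{3r+1}$ and have a non-liftable space of relations. Put $q=2^r$ and $Q=q^r$. As $p<Q^r$, we can write
$$p=\sum_{0\le i,j<r}E_{ij}\,q^jQ^i,\qquad0\le E_{ij}<q.$$
Write vectors as $(u\mid x\mid y\mid z)$, where $u\in\Z$ and $x,y,z\in\Z^r$ are indexed by $0,\dots,r-1$, and let $\one=(1,\dots,1)$. Take the following vectors:
\begin{enumerate}[(i)]
\item the $3r+1$ unit vectors and $(1\mid\one\mid\one\mid\one)$;
\item $(1\mid e_t\mid\one\mid0)$ for $0\le t<r$, and $(1\mid\one\mid2\cdot\one\mid0)$;
\item for $a=2,q,Q$ in turn, the four vectors with $u=1$ whose last $3r$ coordinates are
$$(a,a,a,\dots),\quad(1,a,1,a,\dots),\quad(a,1,a,1,\dots),\quad(1,a,a^2,\dots,a^{3r-1});$$
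\item $(1\mid1,2,\dots,2^{r-1}\mid E_{i0},\dots,E_{i,r-1}\mid e_i)$ for $0\le i<r$;
\item $(1\mid q^j\one\mid e_j\mid0)$ for $0\le j<r$;
\item $(1\mid pe_0\mid y\mid z)$, where $z_i=Q^i$ and $y_j=\sum_iE_{ij}Q^i$.
\end{enumerate}
There are $6r+16$ of them. Suppose that their reductions have lifts modulo $p^2$ to which all relations lift. After a change of basis and rescaling, both trivial modulo $p$, we may assume that the vectors in (i) are their own lifts and that all other lifts have $u=1$. Call a listed vector \emph{rigid} if it is congruent to its lift modulo $p^2$.

Denote the $3r+1$ coordinates by $X_i$. Call an equation $X_j=\sum_{t\in J}a_tX_t$, with $j\notin J$, \emph{available} if for each $t\in J$ some rigid vector has $X_t=1$, $X_j=a_t$, and $X_{t'}=0$ for $t'\in J\setminus\{t\}$. These rigid vectors, together with the unit vectors indexed outside $J\cup\{j\}$, satisfy the equation and span its solution space modulo $p$. Since relations lift with the same support, we obtain the following rule: \emph{if a listed vector satisfies an available equation modulo $p$, then its lift satisfies it modulo $p^2$.}

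By (i), all equations $X_j=0$ and $X_j=X_t$ are available. So the first $r$ vectors in (ii) are rigid. They make $y_j=\sum_{t\in J}x_t$ available for all $j$ and $J$, and hence the last vector in (ii) is rigid.

For each $a$ in (iii), an earlier rigid vector has a coordinate equal to $a$. So the first of the four vectors is rigid, and then so are the second and third. These make $X_{i+1}=aX_i$ available within the last $3r$ coordinates. Thus the fourth vector is rigid, and it has a coordinate $a^r$, as needed for the next value of $a$.

The binary expansions of the $E_{ij}$ now show that the vectors in (iv) are rigid. Those in (v) are rigid because $x_j=q^ju$ is available. Together they make $y_j=\sum_iE_{ij}z_i$ and $x_0=\sum_jq^jy_j$ available. Hence the vector in (vi) is rigid, and its lift has $x_0=p$. But this vector satisfies the available equation $x_0=0$ modulo $p$. So $p\equiv0\pmod{p^2}$, a contradiction.
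\end{proof}

\section{Some results on $p$-groups}\label{sec:pgroups}

In this section $D=(n+2)^n$, $p>D^{n+2}$, $V=\F_p^d$ with $d\le n$, and $G$ is a $p$-group of permutations of $V$ containing $T$. In the coordinates of Lemma~\ref{basic}(b), let $K_j(G)$ be the normal subgroup of $G$ consisting of the $g$ with $f_{g,i}=0$ for all $i<j$. The map $g\mapsto f_{g,j}$ is a homomorphism on $K_j(G)$. Its image $M_j(G)$ is a translation-invariant space of functions.

Call $S\subseteq V$ \emph{tame} if $S=P(\F_p^r)$ for some $r$ and some polynomial map $P$ of degree at most $D$ which has a left inverse $P':V\to\F_p^r$ of degree at most $D^{n-1}$. In this case $S=\{v\mid P(P'(v))=v\}$, so $S$ is the common zero set of some polynomials of degree at most $D^n$.

\begin{lem}\label{weights}
Suppose that all functions in $M_1(G),\dots,M_d(G)$ have degree at most $n$. Then
\begin{enumerate}[\rm(a)]
\item for $g_1,\dots,g_r\in G$ and $x\in V$, the point $g_1^{a_1}\cdots g_r^{a_r}(x)$ is a polynomial of degree at most $D$ in $a_1,\dots,a_r$;
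\item every orbit of $G_0$ is tame.
\end{enumerate}
\end{lem}

\begin{proof}
Give $x_j$ the weight $\omega_j=(n+2)^{j-1}$, and let the \emph{weight} of a function be its weighted degree. By expanding in products of binomial coefficients we see that, for $e\ge0$, a function $f$ has weight at most $e$ if and only if each $\Delta_{e_i}f$ has weight at most $e-\omega_i$.

We show by induction on $j$ that $f_{g,j}$ has weight less than $\omega_j$ for all $g\in G$. This is clear for $j=1$. Let $j>1$, and let $G(e)$ be the set of $g\in G$ such that $f\mapsto f\circ g-f$ lowers the weight of every function of $x_1,\dots,x_{j-1}$ by at least $e$. By induction $G=G(1)$. Also $[G(e),G(e')]\subseteq G(e+e')$, and $\tau_{e_i}\in G(\omega_i)$ for $i<j$.

We claim that $f_{g,j}$ has weight at most $\omega_j-e$ whenever $g\in G(e)$ and $1\le e\le2\omega_{j-1}$. If $e>\omega_{j-1}$, then $g\in K_j(G)$, and the weight is at most $n\omega_{j-1}\le\omega_j-e$. For smaller $e$ we use descending induction. For $i<j$ the element $h=\tau_{e_i}^{-1}g\tau_{e_i}g^{-1}$ lies in $G(e+\omega_i)$, and $\Delta_{e_i}f_{g,j}=f_{h,j}\circ g$. This has weight at most $\omega_j-e-\omega_i$, and the claim follows. The case $e=1$ completes the induction on $j$.

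Thus $\delta_g:f\mapsto f\circ g-f$ lowers the weight of every function on $V$. Since $f\circ g^a=\sum_i\binom ai\delta_g^if$ and the coordinates have weight at most $D<p$, part (a) follows.

For (b), let $s\in V$, and let $H_j$ be the subgroup of $G_0$ preserving the first $j$ coordinates of $s$. Each index $|H_{j-1}:H_j|$ is $1$ or $p$. Let $j_1<\dots<j_r$ be the places where it is $p$, and choose $h_i\in H_{j_i-1}$ adding $1$ to coordinate $j_i$ of $s$. The orbit of $s$ is the image of $P(a)=h_1^{a_1}\cdots h_r^{a_r}(s)$. By the triangular form of $G$ and by (a),
$$P(a)_{j_i}=a_i+Q_i(a_1,\dots,a_{i-1}),\qquad\deg Q_i\le D.$$
Solving successively, we express $a_i$ as a polynomial of degree at most $D^{i-1}$ in $P(a)$.
\end{proof}

The next result needs no assumption on degrees.

\begin{prop}\label{tame}
Let $S$ be an orbit of $G_0$, and put $U=\langle S\rangle$ and $W=\rad(S)$. Then $S$ is tame. Moreover, if $g\in G$ and $g(0)\in U$, then $m\mapsto g^m(0)+W$ is a polynomial map to $U/W$ of degree at most $D$.
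\end{prop}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. The setwise stabilizer of $U$ induces on $U/W$ a $p$-group containing the translations. The set $S/W$ is an orbit of its point stabilizer, spans $U/W$ and has trivial radical. If $S/W$ is tame, then so is $S$. Hence we may assume that $U=V$ and $W=0$.

\medskip
\noindent{\bf Claim.}\; There are no nonzero $w\in V$ and $\ell\in V^*$ such that $\ell(e_d)=0$ and $s+\langle w\rangle\subseteq S$ for all $s\in S$ with $\ell(s)\ne0$.
\medskip

Suppose that $w$ and $\ell$ exist. By induction the image of $S$ in $V/\langle e_d\rangle$ is tame, and the fibres of $S$ over this image have equal size. As $\ell$ is not zero on $S$, the Schwartz--Zippel lemma shows that it vanishes on at most $D|S|/p$ points of $S$. So $|S\setminus(S+y)|\le D|S|/p$ for all $y\in\langle w\rangle$.

The number $|S\cap(S+y)|$ counts the common out-neighbours of $0$ and $y$, and so depends only on the $G_0$-orbit of $y$. By Lemma~\ref{basic}(a), the bound therefore holds for all multiples $y$ of elements of $G_0w$. Every element of $Y=\langle G_0w\rangle$ is a sum of at most $n$ such multiples. Hence
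$$|S\cap(S+y)|\ge(1-nD/p)|S|>|S|/2\qquad(y\in Y).$$
The cosets of $Y$ which meet $S$ are permuted transitively by $G_0$, so they all meet $S$ in the same number of points, a power of $p$. Averaging over $y$ shows that this number exceeds $|Y|/2$. So it equals $|Y|$, and $Y\le\rad(S)=0$. This contradiction proves the Claim.

\medskip
By Lemma~\ref{weights}, it suffices to show that all functions in $M_j(G)$ have degree less than $n$. We use descending induction on $j$. The group
$$K=\{g\in K_j(G)\mid\deg f_{g,j}\le n\}$$
is normalized by $T$, and $H=KT$ satisfies the hypothesis of Lemma~\ref{weights}. For $s\in S$, let $O_s\subseteq S$ be the $H_0$-orbit of $s$, and let $\mathcal Q_s$ be the space of polynomials of degree at most $D^n$ vanishing on $O_s$. Since $O_s$ is tame, it is the common zero set of $\mathcal Q_s$. Define the tangent space
$$Y_s=\{w\in V\mid w\cdot\nabla Q(s)=0\text{ for all }Q\in\mathcal Q_s\}.$$

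We first show that for each $w\ne0$,
\begin{equation}\label{span}
V=\langle e_d\rangle+\langle s\in S\mid w\notin Y_s\rangle.
\end{equation}
Otherwise some $\ell\ne0$ vanishes on the right-hand side. Let $s\in S$ with $\ell(s)\ne0$, let $P$ parametrize $O_s$, and let $Q\in\mathcal Q_s$. The product of $\ell\circ P$ and $(w\cdot\nabla Q)\circ P$ vanishes everywhere and has degree at most $D^{n+1}<p$, so it is the zero polynomial. As $\ell\circ P\ne0$, we get $w\cdot\nabla Q\in\mathcal Q_s$. Iterating and applying Taylor's formula gives $s+\langle w\rangle\subseteq O_s$, contrary to the Claim. This proves \eqref{span}.

Call $\xi:V\to V$ \emph{admissible} if $\Delta_{e_d}\xi=0$ and $\Delta_s\xi$ takes values in $Y_s$ for every $s\in S$. If an admissible $\xi$ takes values in a subspace $Y$, then $\deg\xi<\dim Y$. Indeed, this is clear for $Y=0$. Otherwise choose $0\ne w\in Y$. Whenever $w\notin Y_s$, the admissible map $\Delta_s\xi$ takes values in the proper subspace $Y\cap Y_s$. The assertion now follows from \eqref{span} by induction on $\dim Y$.

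For $g\in K$, let $\xi(x)$ be the derivative at $m=0$ of the polynomial $g^m(x)$. As $g$ commutes with $\tau_{e_d}$, we have $\Delta_{e_d}\xi=0$. For $s\in S$ the point $g^m(x+s)-g^m(x)$ lies in $O_s$ for all $m$. Substituting it in $Q\in\mathcal Q_s$ gives a polynomial in $m$ of degree less than $p$, which must be zero. Differentiating at $m=0$ gives $\Delta_s\xi(x)\in Y_s$. So $\xi$ is admissible, and its $j$th coordinate $f_{g,j}$ has degree less than $n$.

Thus $M_j(G)$ contains no function of degree exactly $n$. Being closed under differences, it contains none of larger degree.
\end{proof}

\section{Liftable spaces of relations}\label{sec:div}

The purpose of this section is to prove the following converse to the construction of \eqref{system}. Only the relations in $\Lambda$ are assumed to lift, and only modulo $p^2$. This is what leads to the exponent $3$ in Theorem~\ref{lower}.

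\begin{prop}\label{div}
Let $\Lambda$ be a liftable space of relations among nonzero vectors $s_1,\dots,s_k\in V$. Let $D\ge1$ and $M=(D+1)(2k)^k$, and suppose that $p\ge3k^3M^2$. If $g=(g_1,\dots,g_k):V\to\Lambda$ satisfies $\Delta_{s_j}^{D+1}g_j=0$ for all $j$, then $\sum_j\partial_{s_j}g_j=0$.
\end{prop}

We may assume that the $s_j$ span $V$, by treating each coset of their span separately and projecting the lifts $\tilde s_j$ onto a free summand which lifts this span. So $\dim V\le k$.

Let $E=\F_p^k/\Lambda$, and let $u_j\in E$ be the image of the $j$th unit vector. The relations among the $u_j$ are exactly the elements of $\Lambda$. Write $E=V\oplus K$, where $K$ is the kernel of the map $u_j\mapsto s_j$. Let $X=X_V\oplus X_K$ be a free $\Z_p$-module with $X_V/pX_V=V$ and $X_K/pX_K=K$, and put $Y=pX_V\oplus X_K$. Choose $x_j\in X$ lifting $u_j$, with first component congruent to $\tilde s_j$ modulo $p^2$. Since $\Lambda$ is liftable,
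\begin{equation}\label{approx}
u_j\in\langle u_i\mid i\in J\rangle\quad\Longrightarrow\quad x_j\in\sum_{i\in J}\Z_px_i+pY.
\end{equation}

Let $R=\F_p[[X]]$ be the completed group algebra. For any basis $(t_i)$ of $X$, it is the ring of formal power series in the variables $[t_i]-1$. Let $\mathfrak m$ be its maximal ideal, and let $\mathfrak a$ be the kernel of $R\to\F_p[X/Y]=\F_p[V]$. Put
$$R_\sigma=\sum_{pi+j\ge\sigma}\mathfrak a^i\mathfrak m^j.$$
Call a basis of $X$ \emph{adapted} if its reduction contains a basis of $K$. For such a basis, give weight $p$ to the variables belonging to $K$ and weight $1$ to the others. The ideal $\mathfrak a$ is generated by the former variables and the $p$th powers of the latter. Hence $R_\sigma$ consists of the series whose \emph{order}, that is, the least weight of a monomial, is at least $\sigma$. In particular, the order does not depend on the adapted basis and is additive on products. We have
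\begin{equation}\label{filt}
R_{pk}\subseteq\mathfrak a,\qquad[py]-1=([y]-1)^p\in R_{p^2}\quad(y\in Y).
\end{equation}

A \emph{flat} is a nonzero subspace of $E$ spanned by some of the $u_j$. Put $y_j=[x_j]-1$. For a flat $F$, let $I_F$ be the ideal generated by the $y_j$ with $u_j\in F$, and let $y_F$ be the product of the other $y_j$. Choose a basis of $F$ among the $u_j$, and let $X_F$ be the direct summand of $X$ spanned by the corresponding $x_j$. By \eqref{approx} and \eqref{filt}, the $y_j$ belonging to any such basis generate $I_F$ modulo $R_{p^2}$.

\begin{lem}\label{separate}
Let $F$ be a flat, $N\ge1$, $2kN\le M$ and $\sigma\le p^2$. Suppose that $f\in I_{F'}^{2kN}+R_\sigma$ for every flat $F'\supset F$ of dimension $\dim F+1$. Then
$$f\in I_F^N+y_F^NR+R_{\sigma-2pk^2M^2}.$$
\end{lem}

\begin{proof}
If $F=E$, then $y_F=1$ and there is nothing to prove. Otherwise let $F_1,\dots,F_b$, $b\le k$, be the flats $F'$ in question. Choose an adapted basis of $X$ containing a basis of $X_F$. This gives $X=X_F\oplus X'$ and $R=R'[[z]]$, where $R'=\F_p[[X']]$ and $z$ is the list of variables belonging to $X_F$. Put $R'_\rho=R'\cap R_\rho$.

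Let $t_a$ be the $X'$-component of some $x_j$ with $u_j\in F_a\setminus F$, and put $\eta_a=[t_a]-1$ and $\eta=\eta_1\cdots\eta_b$. Modulo $R_{p^2}$ we have $I_F=(z)$ and $I_{F_a}=(z,\eta_a)$. The $t_a$ span distinct lines modulo $p$, and each of them extends to an adapted basis of $X'$. So $\eta_a$ has order at most $p$, and the order induced on $R'/(\eta_a)$ is additive on products. For $a'\ne a$, the image of $\eta_{a'}$ in $R'/(\eta_a)$ has a nonzero linear term, and so has order at most $p$.

\medskip
\noindent{\bf Claim.}\; If $m\le M$ and $h\in\eta_a^mR'+R'_\rho$ for all $a$, then $h\in\eta^mR'+R'_{\rho-pk^2M^2}$.
\medskip

We extract the at most $kM$ factors of $\eta^m$ one at a time. Suppose that $h\equiv\pi\eta_a^ih_1\pmod{R'_{\rho'}}$, where $\rho'\le\rho$, $i<m$, and $\pi$ is a product of at most $(k-1)M$ factors $\eta_{a'}$ with $a'\ne a$. Comparing with the hypothesis and cancelling $\eta_a^i$, we get $\pi h_1\in\eta_aR'+R'_{\rho'-pi}$. Cancelling $\pi$ in $R'/(\eta_a)$, we get $h_1\in\eta_aR'+R'_{\rho'-pkM}$. So one more factor can be extracted at a cost of $pkM$, and the Claim follows.

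\medskip
Write $f=\sum_\alpha f_\alpha z^\alpha$ with $f_\alpha\in R'$. For $|\alpha|<2kN$ the hypothesis gives $f_\alpha\in\eta_a^{2kN-|\alpha|}R'+R'_{\sigma-pM}$ for all $a$. By the Claim,
$$f\in(z,\eta)^{2kN}+R_{\sigma-2pk^2M^2}.$$
Now work modulo $R_{p^2}$. By \eqref{approx}, each factor of $y_F$ is congruent modulo $(z)$ to a unit multiple of some $\eta_a$. Hence $\eta^k\in(z,y_F)$, and so
$(z,\eta)^{2kN}\subseteq(z,y_F)^{2N}\subseteq I_F^N+y_F^NR$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{div}]
For $x\in X$ put $\mathcal L(x)=\sum_{i=1}^{p-1}(-1)^{i-1}([x]-1)^i/i$. The functional equation of the logarithm holds in degrees less than $p$. So $\mathcal L$ is additive on $X_F$ modulo $I_F^p$, and it maps $pX_F$ into $I_F^p$. By \eqref{approx} and \eqref{filt}, there is therefore a linear map $\mathcal L_F:F\to R$ with
$$\mathcal L_F(u_j)\equiv\mathcal L(x_j)\pmod{I_F^p+R_{p^2}}\qquad(u_j\in F).$$
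We patch these maps together. For $1\le e\le k+1$ put
$$N(e)=(D+1)(2k)^{e-1},\qquad\sigma(e)=p^2-2pk^2M^2(k+1-e).$$
By descending induction on $e$ we construct linear maps $\theta_e:E\to R$ such that
\begin{equation}\label{patch}
\theta_e(u_j)\equiv\mathcal L(x_j)\pmod{I_F^{N(e)}+R_{\sigma(e)}}
\end{equation}
whenever $F$ is a flat of dimension at least $e$ containing $u_j$.

Take $\theta_{k+1}=0$. Given $\theta_{e+1}$, let $F$ be a flat of dimension $e$. Since $N(e+1)\le M\le p$, the values of $\theta_{e+1}-\mathcal L_F$ on $F$ lie in $I_{F'}^{N(e+1)}+R_{\sigma(e+1)}$ for every flat $F'\supsetneq F$. Apply Lemma~\ref{separate} on a basis of $F$ and extend linearly. We obtain a linear map $\varepsilon_F:E\to y_F^{N(e)}R$ which agrees on $F$ with $\theta_{e+1}-\mathcal L_F$ modulo $I_F^{N(e)}+R_{\sigma(e)}$. Every other flat $F''$ of dimension at least $e$ contains some $u_j\notin F$, so the values of $\varepsilon_F$ lie in $I_{F''}^{N(e)}$. Hence $\theta_e=\theta_{e+1}-\sum_{\dim F=e}\varepsilon_F$ satisfies \eqref{patch}.

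Let $\theta:E\to\F_p[V]$ be the reduction of $\theta_1$ modulo $\mathfrak a$. We have $\sigma(1)\ge pk$. So \eqref{filt} and \eqref{patch}, with $F=\langle u_j\rangle$, give $\theta(u_j)\equiv\partial_{s_j}$ modulo $\Delta_{s_j}^{D+1}$. Write $\theta(u)=\sum_{v\in V}\vartheta_v(u)[v]$ with $\vartheta_v\in E^*$. Then
$$\sum_j\partial_{s_j}g_j(x)=\sum_j(\theta(u_j)g_j)(x)=\sum_{v\in V}\vartheta_v\Big(\sum_jg_j(x+v)u_j\Big)=0,$$
because $g(x+v)\in\Lambda$.
\end{proof}

\section{The exceptional primes}\label{sec:primes}

In this section we prove the following result.

\begin{prop}\label{lift}
For each $n$ there is a positive integer $N$ with $\log N\le2^{O(n^3)}$ such that the following holds for every prime $p\nmid N$. Let $V=\F_p^n$ and $k\le n^2+1$, and let $s_1,\dots,s_k\in V$ and $\lambda_1,\dots,\lambda_k\in V^*$ satisfy $\sum_j\lambda_j(v)s_j=0$ for all $v\in V$. Then the space $\Lambda=\{(\lambda_1(v),\dots,\lambda_k(v))\mid v\in V\}$ is liftable.
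\end{prop}

The proof uses two lemmas. The \emph{norm} of a polynomial is the sum of the absolute values of its coefficients. We use B\'ezout's inequality: the degrees of the irreducible components of an intersection of hypersurfaces sum to at most the product of the degrees of the hypersurfaces. We also use the fact that $e$ proper subspaces of $\C^t$ cannot cover $\{0,\dots,e\}^t$.

\begin{lem}\label{gradient}
Let $\Phi\in\Z[x_1,\dots,x_\nu]$ have degree at most $4$ and norm at most $2^\nu$. There is a positive integer $N$ with $\log N\le2^{O(\nu)}$ such that, for every prime $p\nmid N$ and every $x\in\Z^\nu$,
$$\Phi(x)\equiv0,\ \ \nabla\Phi(x)\equiv0\pmod p\quad\Longrightarrow\quad\Phi(x)\equiv0\pmod{p^2}.$$
\end{lem}

\begin{proof}
We may assume that $\Phi\ne0$. The set
$$Z=\{(x,\xi)\in\C^{2\nu}\mid\Phi(x)\ne0,\ \nabla\Phi(x)=\Phi(x)\xi\}$$
is irreducible of dimension $\nu$. It is closed. For otherwise its closure contains a holomorphic arc $(x(t),\xi(t))$ along which $u(t)=\Phi(x(t))$ vanishes at $0$ but not identically, and this contradicts $u'=(\xi\cdot x')u$. By B\'ezout's inequality, $\deg Z\le5^\nu$.

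Choose linear forms $\psi_1,\dots,\psi_\nu$ in $(x,\xi)$, with coefficients in $\{0,\dots,5^\nu\}$, which have no common zero on the part of $Z$ at infinity. This can be done one form at a time, each cutting the at most $5^\nu$ remaining components properly. Then $\psi:Z\to\C^\nu$ is finite and surjective. So the image of $(\Phi,\psi):Z\to\C^{1+\nu}$ is a closed irreducible hypersurface defined over $\mathbb Q$. Let $F(y_0,y)\in\Z[y_0,y_1,\dots,y_\nu]$ be its primitive irreducible equation. The hypersurface misses $y_0=0$, so $F(0,y)$ is a nonzero constant $\pm N$.

Suppose that $p$ divides $\nabla\Phi(x)$ and divides $\Phi(x)$ exactly once. Then $\xi=\nabla\Phi(x)/\Phi(x)$ is $p$-integral, and reducing $F(\Phi(x),\psi(x,\xi))=0$ modulo $p$ gives $p\mid N$. It remains to bound $N$.

The polynomials $g_i=\Phi(x)y_i-\psi_i(\Phi(x)x,\nabla\Phi(x))$ have degree at most $5$ in $x$ and norm $2^{O(\nu)}$. Consider the equations
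\begin{equation}\label{perturb}
x_i^6=t\,g_i(x,y),\qquad1\le i\le\nu.
\end{equation}
Multiply by $\Phi$ each of the $6^\nu$ monomials in $x$ with all exponents at most $5$, and reduce the product by \eqref{perturb} to a combination of these monomials. Each substitution lowers the degree in $x$, so $5\nu+4$ rounds suffice. We obtain a $6^\nu\times6^\nu$ matrix over $\Z[y,t]$ with entries of norm $2^{O(\nu^2)}$. Its characteristic polynomial $\chi(y_0,y,t)$ vanishes at $y_0=\Phi(x)$ for every solution of \eqref{perturb}. Let $H(y_0,y)\ne0$ be the leading coefficient of $\chi$ with respect to $t$. The logarithm of the norm of $H$ is at most $2^{O(\nu)}$.

At a general point $(x,\xi)$ of $Z$ the map $\psi$ is a local isomorphism. So, with $y=\psi(x,\xi)$, the point $x$ is a nondegenerate common zero of the $g_i(\cdot,y)$. By the implicit function theorem it is a limit of solutions of \eqref{perturb} as $t\to\infty$. Hence $H(\Phi(x),y)=0$, and $F$ divides $H$ over $\Z$. The Mahler measure $\mu$ is multiplicative and is at least $1$ on nonzero integer polynomials. It is at least the absolute value of the constant term and at most the norm. Thus $N\le\mu(F)\le\mu(H)$, and $\log N\le2^{O(\nu)}$.
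\end{proof}

We need the arithmetic Nullstellensatz of D'Andrea, Krick and Sombra. The statement below is the first theorem of the introduction of \cite{DKS}, applied to affine space.

\begin{prop}\label{null}
Let $f_1,\dots,f_s\in\Z[x_1,\dots,x_\nu]$, $s\le\nu+1$, have no common complex zero. Suppose that $\deg f_i\le d_i$ with $d_i\ge1$, and that all coefficients have absolute value at most $\exp(h)$, where $h\ge0$. Then the ideal generated by the $f_i$ contains a positive integer $\alpha$ with
$$\ln\alpha\le d_1\cdots d_s\big(sh+(4\nu+8)\ln(\nu+3)\big).$$
\end{prop}

\begin{lem}\label{patterns}
Let $A_i,B_i\in\Z[x_1,\dots,x_\nu]$, $1\le i\le I\le\nu^2$, have degree at most $2$ and norm at most $\nu$. There are a family $\mathcal P$ of at most $4^{\nu+1}$ subsets of $\{1,\dots,I\}$ and a positive integer $N$ with $\log N\le2^{O(\nu)}$ having the following property. If $p\nmid N$ and $x\in\F_p^\nu$ satisfies $A_i(x)B_i(x)=0$ for all $i$, then there is $\Pi\in\mathcal P$ such that $B_i(x)=0$ for $i\in\Pi$ and $A_i(x)=0$ for $i\notin\Pi$.
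\end{lem}

\begin{proof}
Let $\mathcal V\subseteq\C^\nu$ be the common zero set of the $A_iB_i$. It is also the zero set of $\nu+1$ linear combinations $f_0,\dots,f_\nu$ of these products with coefficients in $\{0,\dots,4^\nu\}$. Indeed, we can choose each $f_j$ to cut properly those components of the zero set of its predecessors which are not contained in $\mathcal V$. So $\mathcal V$ has at most $4^{\nu+1}$ irreducible components $Z$. Let $\mathcal P$ consist of the sets $\Pi_Z=\{i\mid B_i\text{ vanishes on }Z\}$. For $i\notin\Pi_Z$, the polynomial $A_i$ vanishes on $Z$. Hence
$$h(x,t)=\prod_Z\Big(\sum_{i\in\Pi_Z}B_i(x)t^i+\sum_{i\notin\Pi_Z}A_i(x)t^i\Big)$$
vanishes on $\mathcal V\times\C$. Its degree in $t$ is at most $e=4^{\nu+1}I$.

For each $t\in\{0,\dots,e\}$, the $\nu+2$ polynomials $f_0,\dots,f_\nu,\,1-yh(x,t)$ in the $\nu+1$ variables $(x,y)$ have no common complex zero. The product of their degrees and the logarithms of their norms are at most $2^{O(\nu)}$. Proposition~\ref{null} gives a positive integer $\alpha_t$ in their ideal with $\log\alpha_t\le2^{O(\nu)}$. Put $N=e!\prod_t\alpha_t$. For $p$ and $x$ as in the statement, $h(x,t)$ vanishes at $e+1$ distinct values of $t\in\F_p$. So one of its factors is the zero polynomial in $t$, as required.
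\end{proof}

\begin{proof}[Proof of Proposition~\ref{lift}]
Put $m=n^2+1$. Regard the coordinates of vectors $s_j,v_a$ and linear forms $\lambda_j,\ell_a$, $1\le j,a\le m$, as $\nu=4nm$ variables. Apply Lemma~\ref{patterns} to $A_{ja}=\lambda_j(v_a)$ and $B_{ja}=\ell_a(s_j)$. For each $\Pi\in\mathcal P$, apply Lemma~\ref{gradient} to
$$\Phi_\Pi=\sum_{(j,a)\in\Pi}\lambda_j(v_a)\,\ell_a(s_j).$$
Let $N$ be the product of all the integers obtained. Then $\log N\le2^{O(n^3)}$.

Suppose that $p\nmid N$ and that $\Lambda$ is not liftable. Take pairs $(w^a,\ell_a)$ as in Lemma~\ref{cert}, and write $w^a_j=\lambda_j(v_a)$. After padding with zeros we obtain a point $x\in\F_p^\nu$. By Lemma~\ref{cert}(a), there is $\Pi\in\mathcal P$ such that $\ell_a(s_j)=0$ on $\Pi$ and $w^a_j=0$ off $\Pi$. So $\Phi_\Pi$ vanishes at $x$, as do its gradients with respect to $\lambda_j$ and $v_a$. Its gradient with respect to $s_j$ is $\sum_aw^a_j\ell_a=0$, and that with respect to $\ell_a$ is $\sum_jw^a_js_j=0$. Hence $p^2$ divides $\Phi_\Pi(\hat x)$.

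On the other hand, $p$ divides $\hat\ell_a(\hat s_j)$ on $\Pi$, and $\hat w^a_j=0$ off $\Pi$. Therefore
$$\Phi_\Pi(\hat x)\equiv\sum_{j,a}\hat w^a_j\,\hat\ell_a(\hat s_j)\equiv p\sum_a\ell_a(b(w^a))\pmod{p^2}.$$
This contradicts Lemma~\ref{cert}(c).
\end{proof}

\section{Proofs of Theorems~\ref{lower} and~\ref{main}}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{lower}]
Put $D=(n+2)^n$, $m=n^2+1$ and
$$P=\max\{D^{n+2},\ 3m^3(D+1)^2(2m)^{2m}\}\le2^{O(n^3)}.$$
Let $N_n=P!\,N$, with $N$ as in Proposition~\ref{lift}. Then $\log N_n\le2^{O(n^3)}$.

Let $p\nmid N_n$ and $V=\F_p^n$, and let $\varphi$ be an isomorphism from $\Cay(V,S)$ to $\Cay(V,S')$. Both $T$ and $\varphi T\varphi^{-1}$ are groups of automorphisms of $\Cay(V,S')$. As in \cite{Babai}, we use Sylow's theorem. After composing $\varphi$ with an automorphism of $\Cay(V,S')$, we may assume that $G=\langle T,\varphi T\varphi^{-1}\rangle$ is a $p$-group. After composing it with a translation, we may also assume that $\varphi(0)=0$. Then $\varphi(S)=S'$, and $S'$ is $G_0$-invariant.

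For $s\ne0$, let $O(s)$ be the $G_0$-orbit of $\varphi(s)$, and put $W(s)=\rad(O(s))$. It suffices to find a linear map $L$ with $Ls\in O(s)$ for all $s\ne0$, because such a map is invertible and takes $S$ to $S'$.

For $x\in V$, the element $g=\tau_{-\varphi(x)}\varphi\tau_s\varphi^{-1}\tau_{\varphi(x)}$ of $G$ satisfies $g^t(0)=\varphi(x+ts)-\varphi(x)$. Also $g(0)\in O(s)$, since it is the image of $\varphi(s)$ under $\tau_{-\varphi(x)}\varphi\tau_x\varphi^{-1}\in G_0$. By Proposition~\ref{tame}, the map $t\mapsto\varphi(x+ts)+W(s)$ is a polynomial of degree at most $D$. Thus $\Delta_s^{D+1}(\lambda\circ\varphi)=0$ for every $\lambda\in V^*$ vanishing on $W(s)$.

Consider the following linear system in the $n^2$ entries of $L$:
\begin{equation}\label{linear}
\lambda(Ls)=\partial_s(\lambda\circ\varphi)(0)\qquad(0\ne s\in V,\ \lambda\in V^*,\ \lambda(W(s))=0).
\end{equation}
Suppose that it is inconsistent. Then there are $k\le n^2+1$ such pairs $(s_j,\lambda_j)$ with $\sum_js_j\otimes\lambda_j=0$ and $\sum_j\partial_{s_j}(\lambda_j\circ\varphi)(0)\ne0$. The map $(\lambda_j\circ\varphi)_j$ takes values in the space $\Lambda$ of Proposition~\ref{lift}, which is liftable. This contradicts Proposition~\ref{div}. So \eqref{linear} has a solution $L$.

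Fix $s\ne0$. Since $\varphi(0)=0$, there is a polynomial map $F:\F_p\to V$ of degree less than $D$ with $\varphi(ts)\equiv tF(t)$ modulo $W(s)$. By \eqref{linear}, $Ls\equiv F(0)$ modulo $W(s)$. By Lemma~\ref{basic}(a), $\varphi(ts)\in tO(s)$ for $t\ne0$, and so $F(t)\in O(s)$ for $t\ne0$. By Proposition~\ref{tame}, $O(s)$ is the common zero set of some polynomials $Q$ of degree at most $D^n$. Each $Q(F(t))$ has $p-1$ roots and degree at most $D^{n+1}<p-1$, so it vanishes identically. Hence $F(0)\in O(s)$, and so $Ls\in O(s)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Every DCI-group is a CI-group, so Theorems~\ref{upper} and~\ref{lower} apply to both properties.

(a) For large $x$, let $n=\lfloor(\log x/(2C))^{1/3}\rfloor$. Then $N_n$ has at most $\log N_n\le\sqrt x$ prime divisors. For every other prime $p\le x$ we have $r(p)\ge n+1>(\log p/(2C))^{1/3}$. The upper bound holds for all $p\ge59$ by Theorem~\ref{upper}.

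(b) The number in question is at most $\log N_n\le2^{Cn^3}$. By Theorem~\ref{upper}, it is at least the number of primes between $59$ and $2^{t^3}$, where $t=\lfloor(n-16)/6\rfloor$. By Chebyshev's estimate this is $2^{(1/216+o(1))n^3}$.

(c) Every prime $p$ divides $N_{r(p)}$, and so $\log\log p\le Cr(p)^3$.
\end{proof}

\end{document}
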